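\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{note}[thm]{Note}
\def\G{\Gamma}
\def\La{\Lambda}
\def\Om{\Omega}
\def\om{\omega}
\def\fg{\mathfrak g}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathbb H}
\def\E{\mathbb E}

\begin{document}

\begin{center}
{\bf Quasi-Fuchsian Surfaces Of Prescribed Shape\\ In Finite Volume Hyperbolic Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} Closed quasi-Fuchsian surfaces, as nearly totally geodesic as one wishes, are shown to exist in every finite volume real, complex, quaternionic or octonionic hyperbolic manifold of dimension at least three. In a hyperbolic link complement the shape of the surface can be prescribed: every closed quasi-Fuchsian group occurs, up to finite index and an arbitrarily small quasiconformal deformation. The same construction gives Anosov surface subgroups in all uniform lattices of noncompact adjoint semisimple Lie groups.

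\section{Introduction}

A \emph{surface group} is the fundamental group of a closed orientable surface of genus at least two. Throughout, $G$ is a connected semisimple Lie group with trivial center, and $\fg$ is its Lie algebra. We say that $G$ has \emph{rank one} if it is the identity component of the isometry group of a real, complex, quaternionic or octonionic hyperbolic space $X$. We scale $X$ so that its largest sectional curvature is $-1$, and dimension always means real dimension. A representation of a surface group in such a $G$ is \emph{quasi-Fuchsian} if its orbit maps into $X$ are quasi-isometric embeddings. It is then discrete and faithful, has no parabolics, and has a Jordan curve as limit set. For $X=\HH^3$ this is the classical notion. A closed surface in a manifold $\G\backslash X$ is \emph{quasi-Fuchsian} if the induced representation is.

Masters and Zhang \cite{MZ1,MZ2} found closed quasi-Fuchsian surfaces in all hyperbolic knot and link complements, and Baker and Cooper \cite{BC} gave another proof. Cooper and Futer \cite{CF} showed that such surfaces are ubiquitous. Kahn and Wright \cite{KW} showed that they can moreover be taken nearly Fuchsian, as Kahn and Markovi\'c \cite{KM1} had done for closed $3$-manifolds, and Han, Rao and Wan \cite{HRW} counted them. In higher dimensions, closed manifolds were treated by Hamenst\"adt \cite{Ha} and by Kahn and Rao \cite{KR}. For cusped manifolds of dimension at least four, the results known to us concern special classes of lattices, such as arithmetic ones \cite{Dou,EZ}. Our first theorem removes all restrictions on the dimension and the lattice, apart from the necessary exclusion of surfaces.

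\begin{thm}\label{main}
Let $M=\G\backslash X$ be a finite volume real, complex, quaternionic or octonionic hyperbolic manifold of dimension at least three, and let $\epsilon>0$. Then $M$ contains a closed immersed quasi-Fuchsian surface whose second fundamental form has norm less than $\epsilon$. Its limit set can be taken arbitrarily close to the boundary of any given totally geodesic plane of curvature $-1$ in $X$.
\end{thm}

The second theorem is new already for link complements.

\begin{thm}\label{shape}
Let $\G\backslash\HH^3$ have finite volume, let $Q\subset PSL_2(\C)$ be any quasi-Fuchsian surface group, and let $K>1$. Then a finite index subgroup of $Q$ is $K$-quasiconformally conjugate to a subgroup of $\G$. In particular, the Hausdorff dimensions of the limit sets of closed quasi-Fuchsian surfaces in $\G\backslash\HH^3$ are dense in $[1,2]$.
\end{thm}

For Fuchsian $Q$ the first assertion follows from \cite{KM1,KM2,KW}. Rao \cite{Ra} proved the theorem when the manifold is closed and $Q$ has genus two.

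Both theorems come from one statement about lattices. The following notion is essentially due to Bowen \cite{Bo}.

\begin{defi}\label{approx}
Let $\G\subset G$ be a lattice, $\La$ a surface group with a fixed finite symmetric generating set, and $\phi:\La\to G$ a representation. For a neighborhood $U$ of $1\in G$, a \emph{$U$-perturbation} of $\phi$ is a map $f:\La\to G$ with $f(\lambda s)\in f(\lambda)\phi(s)U$ for all $\lambda\in\La$ and all generators $s$. It is \emph{virtually in $\G$} if there are a finite index subgroup $\La'\subset\La$ and a homomorphism $\rho:\La'\to\G$ with
$$f(\lambda'\lambda)=\rho(\lambda')f(\lambda)\qquad(\lambda'\in\La',\ \lambda\in\La).$$
We call $\phi$ \emph{approximable in $\G$} if for every $U$ and every $g\in G$ it has a $U$-perturbation $f$, virtually in $\G$, with $f(1)\in gU$.
\end{defi}

Approximability does not depend on the generating set. Call $\phi$ \emph{Fuchsian} if it is the holonomy of a hyperbolic structure followed by a continuous homomorphism $PSL_2(\R)\to G$. Call $\phi$ \emph{nondegenerate} if no finite index subgroup of $\La$ fixes a nonzero vector of $\fg$ under ${\rm Ad}\circ\phi$. Zariski dense representations are nondegenerate, and so are all quasi-Fuchsian representations in $PSL_2(\C)$.

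\begin{thm}\label{general}
Let $\G\subset G$ be a lattice and let $\phi:\La\to G$ be Fuchsian or nondegenerate. Suppose that either\\
(a) $\G$ is uniform, or\\
(b) $G$ has rank one, $\dim X\geq3$, and $\phi$ is quasi-Fuchsian.\\
Then $\phi$ is approximable in $\G$.
\end{thm}

\begin{cor}\label{anosov}
If $G$ is noncompact, every uniform lattice in $G$ contains an Anosov surface subgroup. Every uniform lattice in $PSL_n(\R)$ contains a Hitchin surface subgroup.
\end{cor}

Bowen \cite{Bo} proved a theorem of this kind for free groups and left the case of surface groups open. Kahn, Labourie and Mozes \cite{KLM} found nearly Fuchsian subgroups in uniform lattices under a ``flip assumption'', which fails for $PSL_n(\R)$. Luo and Yu \cite{LY} recently found non-Hitchin surface subgroups for $n\geq4$. Corollary \ref{anosov} answers both parts of their Question 1.2, and Theorem \ref{general} answers \cite[Questions 1.1 and 1.9]{Ka} for uniform lattices. Note \ref{sharp} shows that Theorem \ref{general} becomes false if $\phi$ is allowed to be arbitrary, or if $\G$ is allowed to be nonuniform of higher rank. We do not address the mere existence of surface subgroups in the latter lattices.

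Here is the plan of the proof. We tile a finite cover of the given surface by octagons, using two multicurves $b$ and $c$. We place its universal cover at random in $\G\backslash G$ and bend it, in the sense of Thurston and of Johnson and Millson \cite{JM}, by small independent random amounts along all lifts of $b$. Bowen's method would now cut this plane into pieces of finitely many types, solve linear equations for their multiplicities, and reglue them. That produces compact surfaces on the two sides of $c$, but gives no reason for their boundaries to match.

The random bending supplies the reason. Along a lift of $c$ one sees a Markov chain, the same from both sides, and neighboring lifts are conditionally independent. We show that the chain can be replaced by a \emph{periodic} process with exactly the same local statistics. The independence lets us prescribe these periodic boundary curves for all the pieces at once. The two surfaces can then be glued along closed curves, as in \cite{KM1}, with no error to correct. To deal with cusps, we reroute the lifts of $c$ around the parts of the plane that lie deep in a cusp, and treat each such part as a single piece, as Bowen does for free groups.

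\section{Octagonal patterns on a surface}

A \emph{pattern} on a closed oriented surface $S_0$ is a pair of transverse multicurves $b$, $c$ cutting $S_0$ into octagons, where $c$ is the common boundary of two complementary subsurfaces $A$ and $B$. Put $\La_0=\pi_1(S_0)$.

\begin{nota}
We call the universal cover of $S_0$ \emph{the plane}. It is cut by \emph{$b$-lines} and \emph{$c$-lines} into \emph{faces}, and we make each face a regular right-angled hyperbolic octagon, so that all lines are geodesics. The distance between two faces is the least number of edges crossed in going from one to the other. Components of the preimages of $A$ and $B$ are \emph{$A$-sheets} and \emph{$B$-sheets}. The faces and $b$-edges in them are \emph{$A$-faces} and \emph{$A$-edges}, or \emph{$B$-faces} and \emph{$B$-edges}. Each vertex lies on one $A$-edge and one $B$-edge. A sheet is convex, so a $b$-line meets it in at most one edge, and its faces are the vertices of a $4$-valent tree. Two faces adjacent in this tree are \emph{neighbors}.

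Given $\phi:\La_0\to G$ and a $b$-line $\beta$, let $Z_\beta$ be the identity component of the centralizer of $\phi({\rm Stab}\,\beta)$, and let $\mathfrak z_\beta$ be its Lie algebra.
\end{nota}

\begin{cond}\label{span}
There is an integer $k$ such that $\mathfrak z_{\beta_1}+\dots+\mathfrak z_{\beta_k}=\fg$ whenever $\beta_1,\dots,\beta_k$ are consecutive $b$-lines crossing a $c$-line.
\end{cond}

\begin{cond}\label{thin}
The group $G$ has rank one, $\dim X\geq 3$, and $\phi$ is quasi-Fuchsian. Moreover there is a $\phi$-equivariant map $t\mapsto p_t$ from faces to $X$ such that
$$u(p_{t'})+u(p_{t''})\geq 4u(p_t)$$
whenever $t',t''$ are distinct neighbors of $t$ and $\log u$ is a Busemann function. Our sign convention is that $\{u<1\}$ is a horoball.
\end{cond}

\begin{lem}\label{pattern}
Let $\phi:\La=\pi_1(S)\to G$ be as in Theorem \ref{general}. There is a finite cover $S_0$ of $S$, with a pattern, such that $\phi|\La_0$ is a limit of representations satisfying Condition \ref{span} and, in case (b), also Condition \ref{thin}.
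\end{lem}

\begin{proof}
For large $R$, take the right-angled octagon with the symmetries of a square in which four alternate sides lie at distance $R$ from the center. Double it along these sides, and then double the result along its boundary. This gives a hyperbolic surface $S_R$ with a pattern, in which $b$ consists of the sides first mentioned. In case (a), let $S_0$ be any common finite cover of the topological surfaces $S$ and $S_R$.

In case (b), fix a hyperbolic metric on $S$ and an equivariant quasi-isometric embedding $\tilde S\to X$. By the Ehrenpreis conjecture, proved in \cite{KM2}, some finite cover $S_0$ of $S$ is $2$-quasiconformally equivalent to a finite cover of $S_R$. So $S_0$ gets a pattern, and we get a $\La_0$-equivariant quasi-isometric embedding $\tilde S_R\to X$ with constants independent of $R$. Let $p_t$ be the image of the center of $t$. The centers of $t'$ and $t''$ are at distance $2R$ from that of $t$, in directions making an angle of at least $\pi/2$. By the Morse lemma, $p_t$ is within distance $C$ of a point $q\in[p_{t'},p_{t''}]$ lying at distance at least $L$ from both ends, where $C$ is independent of $R$ and $L\to\infty$ with $R$. Since the curvature is at most $-1$, we have $u''\geq u$ along geodesics. Hence
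$$u(p_t)\leq e^Cu(q)\leq e^{C-L}\big(u(p_{t'})+u(p_{t''})\big).$$
Fix $R$ with $e^{L-C}\geq5$. Being quasi-Fuchsian is an open property, $\log u$ is $1$-Lipschitz, and there are finitely many triples $(t,t',t'')$ modulo $\La_0$. So Condition \ref{thin} holds for all representations near $\phi|\La_0$. The same is true in any further finite cover. It remains to arrange Condition \ref{span}.

\smallskip\noindent{\bf Case 1.} $\phi$ is Fuchsian.

As a $PSL_2(\R)$-module, $\fg$ is a sum of spaces $V_d$ of binary forms of even degree $2d$. Let a $b$-line $\beta$ cross a $c$-line $\ell$, and let $\theta$ be the angle between the axes of their stabilizers in the given hyperbolic structure. Choose coordinates in which a generator $a$ of ${\rm Stab}\,\ell$ is diagonal and the two axes meet at $i$. Then $\mathfrak z_\beta\cap V_d$ is spanned by
$$(x^2-2\cot\theta\;xy-y^2)^d .$$
The coefficient of $x^{d+j}y^{d-j}$ is a polynomial in $\cot\theta$ of degree exactly $d-|j|$. So, unless $\theta$ lies in a certain finite set, all coefficients are nonzero for all the relevant $d$. The monomials are eigenvectors of $a$ with distinct eigenvalues. By the Vandermonde determinant, any $\dim\fg$ consecutive subspaces $\mathfrak z_{a^j\beta}$ then span $\fg$.

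There are finitely many angles $\theta$, one for each point of $b\cap c$. Each changes strictly monotonically when the hyperbolic structure of $S_0$ is twisted along $c$ \cite[Section 3]{Ke}. So arbitrarily small twists give Condition \ref{span}, with $k=|b\cap c|\dim\fg$.

\smallskip\noindent{\bf Case 2.} $\phi$ is nondegenerate.

Let $G_\C$ be the adjoint group of $\fg\otimes\C$. After passing to a cover of $S_0$ whose degree is divisible by $|\pi_1(G_\C)|$, the representation $\phi|\La_0$ lifts to the universal covering group of $G_\C$. By a theorem of Li \cite{Li}, the liftable representations form an irreducible variety $\mathcal R$, which is a connected component of ${\rm Hom}(\La_0,G_\C)$.

Consider the points of $\mathcal R$ at which every $\mathfrak z_\beta$ has the least possible complex dimension, namely the rank of $G_\C$, and at which Condition \ref{span} holds over $\C$ with the above $k$. They form a Zariski open set $\mathcal R'$. It is nonempty, by Case 1 applied to the principal homomorphism $PSL_2(\R)\to G_\C$. Since $\phi|\La_0$ fixes no nonzero vector of $\fg$, the relator map is a submersion at this representation, over both $\R$ and $\C$ \cite{Go}. So nearby ${\rm Hom}(\La_0,G)$ is a totally real submanifold of $\mathcal R$ of maximal dimension. No open subset of it lies in a proper subvariety of $\mathcal R$. Hence it meets $\mathcal R'$ arbitrarily near $\phi|\La_0$.
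\end{proof}

A limit of approximable representations is clearly approximable. Also $\phi$ is approximable if $\phi|\La_0$ is: extend a perturbation by $f(\lambda_0r)=f(\lambda_0)\phi(r)$, where $r$ runs over a set of coset representatives containing $1$. So Theorem \ref{general} is reduced to the following statement.

\begin{pro}\label{core}
Let $S_0$ have a pattern and let $\phi:\La_0\to G$ satisfy Condition \ref{span}. If $\G$ is not uniform, assume also Condition \ref{thin}. Then $\phi$ is approximable in $\G$.
\end{pro}

We keep these hypotheses until the proposition is proved in Section \ref{assembly}.

\section{Construction of a randomly bent plane}

Put $Y=\G\backslash G$, with its Haar probability measure. Choose representatives for the $\La_0$-orbits of faces, and call one of them $t_0$. For a face $t$, let $\lambda_t\in\La_0$ carry the representative of its orbit to $t$. When $t,t'$ share an edge, $\phi(\lambda_t^{-1}\lambda_{t'})$ depends only on the corresponding edge crossing in $S_0$. We call it the \emph{standard jump}.

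\begin{defi}
A \emph{decoration} of a cover of $S_0$ assigns a \emph{label} $x(t)\in Y$ to each face and a \emph{jump} $g(t,t')\in G$ to each crossing of an edge. We require that $x(t')=x(t)g(t,t')$, that opposite crossings have inverse jumps, and that the product of the four jumps around any vertex is $1$. For a neighborhood $V$ of $1\in G$, the decoration is \emph{$V$-small} if each jump is the standard jump times an element of $V$.
\end{defi}

\begin{lem}\label{decor}
Suppose that for every $V$ and every nonempty open $O\subset Y$, some finite cover of $S_0$ has a $V$-small decoration in which a face over the image of $t_0$ has its label in $O$. Then $\phi$ is approximable in $\G$.
\end{lem}

\begin{proof}
Take for $O$ the image of a small neighborhood of the given $g\in G$. Pass to a component of the cover, with group $\La'$, and lift the decoration to the plane so that $x(t_0)\in O$. Choose a lift $D(t_0)\in G$ of $x(t_0)$ near $g$. By the vertex relations, the rule $D(t')=D(t)g(t,t')$ extends $D$ to all faces, and $\G D(t)=x(t)$. The decoration is $\La'$-invariant, so $D(\lambda' t)=\rho(\lambda')D(t)$ for a homomorphism $\rho:\La'\to\G$. Put $f(\lambda)=D(\lambda t_0)$. For a generator $s$, the element $f(\lambda)^{-1}f(\lambda s)$ is a product of boundedly many jumps, and the corresponding standard jumps have product $\phi(s)$. So $f$ is a $U$-perturbation if $V$ is small enough.
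\end{proof}

Fix $V$ and $O$, and co-orient the curves of $b$. For each $b$-line $\beta$, choose a probability measure $\nu_\beta$ on $Z_\beta$ with a smooth compactly supported density, so that $\nu_{\lambda\beta}$ is the conjugate of $\nu_\beta$ by $\phi(\lambda)$. This is possible because $\phi({\rm Stab}\,\beta)$ centralizes $Z_\beta$. For a set of orbit representatives we take the supports very close to $1$, as specified below.

Let $z_\beta$ be independent random elements with laws $\nu_\beta$, and let $y\in Y$ be Haar distributed and independent of them. Define a map $F$ from faces to $G$, up to left multiplication by $\G$, by $\G F(t_0)=y$ and
$$F(t')=F(t)\ \mbox{ across a $c$-edge},\qquad F(t')=F(t)z_\beta\ \mbox{ across $\beta$ in the positive direction}.$$
This is consistent, because the graph dual to the $b$-lines is a tree. We decorate the plane by
$$x(t)=\G F(t)\phi(\lambda_t),\qquad g(t,t')=\phi(\lambda_t)^{-1}F(t)^{-1}F(t')\phi(\lambda_{t'}).$$
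Haar measure is invariant under right translations. Therefore
\begin{equation}\label{haar}
\mbox{for every face $t$, the label $x(t)$ is Haar distributed and independent of $(z_\beta)$.}
\end{equation}
Translating the decoration by $\lambda\in\La_0$ replaces $F(t)$ by $F(\lambda t)\phi(\lambda)$ and $z_\beta$ by $\phi(\lambda)^{-1}z_{\lambda\beta}\phi(\lambda)$. So its law is $\La_0$-invariant.

Jumps across $c$-edges are standard. A jump across $\beta$ is the standard one times $\phi(\lambda_{t'})^{-1}z_\beta^{\pm1}\phi(\lambda_{t'})$, and only finitely many lines occur as $\lambda_{t'}^{-1}\beta$. So by shrinking the supports we make the decoration $V'$-small for every outcome, where $V'$ is a compact neighborhood of $1$ in the interior of $V$.

For $\beta_1,\dots,\beta_k$ as in Condition \ref{span}, the map $(z_1,\dots,z_k)\mapsto z_1^{\pm1}\cdots z_k^{\pm1}$ from $\prod Z_{\beta_i}$ to $G$ is a submersion at the identity. There are finitely many such tuples modulo $\La_0$. Shrinking the supports again, we get that
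\begin{equation}\label{dens}
z_{\beta_1}^{\pm1}\cdots z_{\beta_k}^{\pm1}\ \mbox{ has a bounded density on $G$.}
\end{equation}
If $\G$ is not uniform, put $q_t=F(t)p_t\in X$, and shrink the supports once more so that the next lemma applies.

\begin{lem}\label{cusp}
Suppose that $\G$ is not uniform and the supports are small enough. Then\\
(1) $u(q_{t'})+u(q_{t''})\geq3u(q_t)$ for all $t,t',t'',u$ as in Condition \ref{thin};\\
(2) almost surely, each horoball centered at a cusp point of $\G$ contains $q_t$ for only finitely many $t$.
\end{lem}

\begin{proof}
On balls of any fixed radius, $t\mapsto q_t$ is as close as we like to $t\mapsto p_t$ followed by an isometry. This gives (1). In a Gromov hyperbolic space, a path that is a quasigeodesic with given constants on all segments of a sufficiently large fixed length is a quasigeodesic with controlled constants \cite[Chapter 3]{CDP}. So $t\mapsto q_t$ is a quasi-isometric embedding, and its limit set $J\subset\partial X$ is a circle.

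We claim that $J$ has measure zero. Otherwise it has a density point $\xi$ with respect to a visual metric. Apply translations along a geodesic ending at $\xi$ which bring points tending to $\xi$ back to a base point. After precomposition with deck transformations, a subsequence of the translated maps converges to a quasi-isometric embedding of the set of faces, and the limit sets converge in the Hausdorff topology. By the choice of $\xi$, the new limit set is all of $\partial X$. But $\partial X$ is not a circle, since $\dim X\geq3$.

The null set $F(t_0)^{-1}J$ depends only on $(z_\beta)$. By (\ref{haar}) and Fubini's theorem, $J$ almost surely misses the countable set of cusp points. A horoball containing infinitely many of the $q_t$ has its center in $J$, so (2) follows.
\end{proof}

\section{Construction of black and white pieces}

If $\G$ is not uniform, fix a $\G$-invariant family of disjoint open horoballs, centered at the cusp points, whose complement is compact modulo $\G$. The distances $d(q_t,q_{t'})$ for adjacent faces are uniformly bounded. So we may take the horoballs so small that faces $t,t'$ with $q_t,q_{t'}$ in different horoballs are always at distance more than $k+10$.

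Call a $B$-face $t$ \emph{high} if $q_t$ lies in one of the horoballs. If $\G$ is uniform, no face is high. The $B$-faces that are not high are \emph{black}, and all other faces are \emph{white}. The color of a face is determined by its label and its image in $S_0$, and labels of black faces lie in a fixed compact subset of $Y$.

\begin{lem}\label{far}
Let $t^0,\dots,t^n$, with $n\geq2$, be a path without backtracking in the tree of a $B$-sheet. If $t^0$ and $t^n$ are high and the other faces are black, then $n>k+10$. In particular, a black face has at most one high neighbor.
\end{lem}

\begin{proof}
Otherwise $q_{t^0}$ and $q_{t^n}$ lie in the same horoball $\{u<1\}$. By Lemma \ref{cusp}(1) the sequence $u(q_{t^i})$ is convex, so all its terms are less than $1$. This is a contradiction.
\end{proof}

The two $B$-faces at a vertex are adjacent, so the frontier of the black region is a $1$-manifold. We call its components \emph{borders}, and orient them with black on the left. When a border arrives at a $B$-edge, it goes straight on if the face beyond that edge is black. Otherwise it makes a \emph{turn}: it runs along the $B$-edge and continues around the same black face. By Lemma \ref{far}, a border leaves a black face at the first or second $B$-edge after the one at which it entered. Thus the black faces along a border form a bi-infinite path without backtracking. By Lemma \ref{far} again, a border goes straight through at least $k$ vertices between two turns.

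\begin{defi}
A \emph{seam} is a $b$-edge whose two faces have the same color and whose two ends lie on borders. It has the color of its faces. Cutting the plane along all borders and seams leaves black and white \emph{pieces}. A black (white) \emph{side} is an arc of a border between consecutive ends of black (white) seams.
\end{defi}

Black seams are $B$-edges and white seams are $A$-edges. The boundary of a piece consists alternately of seams and sides. Each edge of a border lies in one black side and one white side. When $\G$ is uniform, the borders, seams, pieces and sides are simply the $c$-lines, $b$-edges, faces and $c$-edges.

\begin{lem}\label{comb}
(1) A border meets a $b$-line in one vertex, in one edge, or not at all.\\
(2) The borders through the two ends of a seam $e$ meet no common $b$-line except the one containing $e$.\\
(3) There is a constant $m$ such that every side has at most $m$ edges.\\
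(4) Almost surely, every piece is compact and has at least three seams in its boundary.
\end{lem}

\begin{proof}
(1) A border lies in one $B$-sheet, and distinct $B$-edges of that sheet lie on distinct $b$-lines. The border visits each $B$-edge at most once, because its path of black faces does not backtrack.

(2) Suppose that $e$ is black, and let $e,e_1,e_2,e_3$ be the $B$-edges of one of its faces, in cyclic order. Followed away from $e$, one border leaves this face at $e_1$, or at $e_2$ if the face beyond $e_1$ is high. The other leaves at $e_3$, or at $e_2$ if the face beyond $e_3$ is high. At most one of these two faces is high. So the borders meet no common $e_i$, and they go into different branches of the tree. The same holds on the other side of $e$.

Suppose that $e$ is white, and let $\ell_1,\ell_2$ be the $c$-lines through its ends. The two borders lie in the $B$-sheets beyond $\ell_1$ and $\ell_2$, so a $b$-line meeting both borders crosses both $\ell_i$. Two such $b$-lines would form a right-angled quadrilateral with $\ell_1$ and $\ell_2$, which is impossible.

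(3) A black side has one or three edges. At an interior vertex of a white side the $A$-edge is not a seam, so both $B$-faces at its other end are high. Hence every black face containing an interior vertex of the side is within distance $2$ of a high face. Successive high faces found in this way are within distance $5$ of each other, so they all belong to one horoball $\{u<1\}$. Along this path of black faces we therefore have $1\leq u(q_t)\leq C$ for a constant $C$. By Lemma \ref{cusp}(1), the second differences of $u(q_t)$ are at least $1$. This bounds the length of the path.

(4) A black piece is a single face, with at least three seams by Lemma \ref{far}. If an $A$-edge is not a seam, each of its faces is adjacent to a high face. So in a white piece with more than one face, every face is within distance $1$ of a high face of the piece. Since the piece is connected, all its high faces belong to one horoball, and it is compact by Lemma \ref{cusp}(2).

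A high face lies in the same piece as the $A$-faces adjacent to it, so every white piece contains an $A$-face. Each of the four branches of the tree at this face contains an edge leading from a face of the piece to a face outside it. These four edges are seams.
\end{proof}

\section{Closing up the borders}

The \emph{state} at a vertex $v$ consists of the image of $v$ in $S_0$, the labels of the four faces at $v$, and the jumps across the four edges at $v$. For a given $v$, it carries the same information as the pair $(x(t),z_\beta)$, where $t$ is any face at $v$ and $\beta$ is the $b$-line through $v$. In particular, the states at the two ends of a $b$-edge determine each other. So the state at $v$ tells us whether $v$ is on a border, which edges the border uses at $v$, and which edges at $v$ are seams.

Let $\Om$ be the space of possible states at vertices on borders. Add the laws of the states at a set of representatives of the $\La_0$-orbits of vertices, restrict to $\Om$, and normalize. This gives a probability measure $\mu$ on $\Om$.

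We shall use \emph{mass transport}. If $\La_0$ acts freely on sets $I$ and $I'$, and $T(i,i')\geq0$ is invariant under the diagonal action, then
$$\sum_{i\in \La_0\backslash I}\ \sum_{i'\in I'}T(i,i')=\sum_{i'\in \La_0\backslash I'}\ \sum_{i\in I}T(i,i').$$
For us $T(i,i')$ is the expected mass sent from $i$ to $i'$ by an equivariant rule.

\begin{lem}\label{markov}
There is a Markov kernel $P$ on $\Om$, preserving $\mu$, with the following properties.\\
(1) Given that a vertex has state $\om\in\Om$, the sequence of states along the border through it has the law of the stationary chain $(\om_j)_{j\in\Z}$ with kernel $P$, conditioned on $\om_0=\om$.\\
(2) Given the states at the ends of a seam, the sequences of states along the two borders through these ends are independent.\\
(3) There are $n$ and $C$ such that $P^n(\om,\cdot)\leq C\mu$ for all $\om$.
\end{lem}

\begin{proof}
(1) Condition on the state at $v$. By (\ref{haar}), the $z_\beta$ with $v\notin\beta$ are still independent, with laws $\nu_\beta$. Follow the border forward from $v$. After a step along a $b$-edge, the new state is determined by the old one. After a step along a $c$-edge, it is determined by the old state and one variable $z_\beta$, which has not been used before by Lemma \ref{comb}(1). So the forward sequence is a Markov chain, and by equivariance its kernel $P$ does not depend on the position in the plane. Passing to the next vertex is an equivariant bijection of the set of vertices on borders. By mass transport, the two-sided sequence with initial law $\mu$ is stationary.

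(2) Explore any finite part of the first border and then any finite part of the second. By Lemma \ref{comb}(2), the second exploration uses only variables not used in the first. So its conditional law is unaffected by the first.

(3) Let $n=2k+10$. Any $n$ steps of a border go straight through $k$ consecutive vertices other than the first two and the last two. Fix the initial vertex $v_0$, its state, and one of the finitely many paths $v_0,\dots,v_n$ that the border can follow. Let $\beta$ and $\beta'$ be the $b$-lines through $v_0$ and $v_n$. Choose faces $t$ at $v_0$ and $t'$ at $v_n$ which lie between $\beta$ and $\beta'$.

We do not condition on the border following this path. The element $F(t)^{-1}F(t')$ is the ordered product of the variables $z^{\pm1}$ of the $b$-lines separating $t$ from $t'$. These are independent of each other, of $z_{\beta'}$, and of the state at $v_0$, and they include $k$ consecutive factors as in (\ref{dens}). So the product has a bounded, compactly supported density on $G$. Since $x(t)$ lies in a fixed compact set, $x(t')$ has a uniformly bounded density on $Y$, and it is independent of $z_{\beta'}$. By (\ref{haar}), the conditional law of the state at $v_n$ is at most a constant times its unconditioned law. Now restrict to the event that the border follows the path, and sum over the paths.
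\end{proof}

The next lemma is a continuous version of the fact that a circulation in a finite directed graph is a sum of cycles.

\begin{lem}\label{cycle}
Let $P$ be a Markov kernel on a standard Borel space $\Om$, preserving a probability measure $\mu$, with $P^n(\om,\cdot)\leq C\mu$ for all $\om$. For each $m\geq 1$ there are $N$ and a shift invariant probability measure $\sigma$ on the $N$-periodic sequences in $\Om$, under which $(\om_0,\dots,\om_m)$ has the same law as under the stationary chain.
\end{lem}

\begin{proof}
The chain of blocks $(\om_j,\dots,\om_{j+m})$ satisfies the hypothesis with $n+m$ in place of $n$. So it is enough to treat $m=1$.

By Doeblin's theorem \cite[V.5--V.6]{Do}, up to a null set $\Om$ is a finite union of ergodic classes. Each class is a union of finitely many cyclically permuted parts, on which the chain approaches equilibrium uniformly and exponentially fast in total variation. It suffices to treat one class, with $d$ parts, for all large $N=2M$ divisible by $d$. For $j\geq n$ let $p_j(x,y)$ be the density of $P^j(x,\cdot)$ with respect to $\mu$. Convergence in total variation and the bound on $P^n$ give $\kappa<1$ such that
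\begin{equation}\label{mix}
p_j(x,y)=d+O(\kappa^j)
\end{equation}
if the part containing $y$ comes $j$ places after the part containing $x$. Otherwise $p_j(x,y)=0$.

Define a measure $\mathcal L$ on $\Om^{\Z/N}$ as follows. Take $(\om_0,\dots,\om_{M+1})$ from the stationary chain and weight it by $p_{M-1}(\om_{M+1},\om_0)/d$. Fill in the other terms by a chain of $M-1$ steps conditioned to run from $\om_{M+1}$ to $\om_0$. For bounded functions $f_j$, regarded as multiplication operators on $L^2(\mu)$,
$$\int\prod_j f_j(\om_j)\,d\mathcal L=\frac1d\,{\rm tr}\,(f_0Pf_1P\cdots f_{N-1}P).$$
Here any product of $n$ or more consecutive factors $f_jP$ has a bounded kernel, so any product of $2n$ or more is of trace class. Since the trace is cyclic, $\mathcal L$ is shift invariant. By (\ref{mix}), its marginal on any $M+2$ consecutive coordinates has density $1+O(\kappa^M)$ with respect to the law of the chain. We now remove this error.

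Let $\mu_2$ be the law of $(\om_0,\om_1)$ under the chain. Let $\mathcal H$ be the closed subspace of $L^\infty(\mu_2)$ consisting of those $h$ for which the two marginals of $h\mu_2$ are equal, and write $\bar h\mu$ for the common marginal. For $h\in\mathcal H$ define a shift invariant signed measure
$$\mathcal L_h=\Big(\int\bar h\,d\mu+\sum_{j=1-M}^{M}\big(h(\om_j,\om_{j+1})-\bar h(\om_j)\big)\Big)\mathcal L .$$
Its marginal on $(\om_0,\om_1)$ has the form $(\mathcal Kh)\mu_2$, where $\mathcal K$ is a linear operator on $\mathcal H$.

For each $j$ in the sum, the indices $0,1,j,j+1$ lie among $M+2$ consecutive ones. So, up to an error $O(\kappa^M)\|h\|$, the $j$-th term contributes to $\mathcal Kh$ the conditional expectation
$$e_j=\E\big[h(\om_j,\om_{j+1})-\bar h(\om_j)\mid\om_0,\om_1\big],$$
taken for the stationary chain. By the Markov property and the definition of $\bar h$,
$$e_j=0\ \ (j>0),\qquad e_0=h(\om_0,\om_1)-\bar h(\om_0),\qquad e_j=\E[\bar h(\om_{j+1})-\bar h(\om_j)\mid\om_0]\ \ (j<0).$$
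The sum telescopes to $h(\om_0,\om_1)-\E[\bar h(\om_{1-M})\mid\om_0]$. Because the two marginals of $h\mu_2$ agree, $\bar h\mu$ gives the same mass to each of the $d$ parts. So by (\ref{mix}) the last expectation is $\int\bar h\,d\mu+O(\kappa^M)\|h\|$. We conclude that
$$\|\mathcal K-{\rm Id}\|=O(N\kappa^M).$$

For large $N$ we can therefore solve $\mathcal Kh=1$, and the solution satisfies $h=1+O(N\kappa^M)$. Then $\mathcal L_h=(1+O(N^2\kappa^M))\mathcal L$ is a positive measure with marginal $\mu_2$. Take $\sigma=\mathcal L_h$.
\end{proof}

Apply Lemma \ref{cycle} to the chain of Lemma \ref{markov}, with $m$ as in Lemma \ref{comb}(3). Given the decorated plane, attach to each side a random $N$-periodic sequence of states, called its \emph{loop}. The loop is drawn from $\sigma$ conditioned to agree with the states at all vertices of the side, and the draws for different sides are independent. The resulting law is still $\La_0$-invariant. A loop can be \emph{read from} any vertex of its side, by giving that vertex the index $0$.

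\begin{lem}\label{loops}
(1) Condition on a vertex $v$ having state $\om\in\Om$. Choose a color and one of the two border edges at $v$. Then the loop of the side of that color containing that edge, read from $v$, has law $\sigma(\,\cdot\mid\om_0=\om)$.\\
(2) Condition on the states at the ends of an oriented seam $e$. The piece on the left of $e$ has a side at each end of $e$, and so gives a pair of loops read from these ends. So does the piece on the right. The two pairs have the same law.
\end{lem}

\begin{proof}
(1) In the sequence of states along the border, the side occupies an interval $I\ni0$ of at most $m$ steps. For a fixed interval $I'$, whether $I=I'$ is decided by the states indexed by $I'$. These states have the same law under the chain as under $\sigma$. So on the event $I=I'$, the loop is distributed as $\sigma$ restricted to the event defined by the same rule. Sum over $I'$, and note that the loop has the same $0$-th term as the border.

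(2) The two sides in either pair lie on the two borders through the ends of $e$. By Lemma \ref{markov}(2) their loops are independent, and (1) gives the law of each. The answer is the same on the left and on the right.
\end{proof}

\section{Finding the right multiplicities}

We first make the data discrete. Let $W$ be a small compact neighborhood of $1\in G$. Choose a locally finite Borel partition of $Y$ into small sets, a base point in each set, and a Borel map $w:Y\to W$ such that $y\,w(y)$ is the base point of the set containing $y$. Arrange that some set of positive measure has its base point in $O$. The \emph{rounded} labels and jumps are
$$\bar x(t)=x(t)\,w(x(t)),\qquad \bar g(t,t')=w(x(t))^{-1}\,g(t,t')\,w(x(t')).$$
They again form a decoration, which is $V$-small if $W$ is small enough. Since $\G$ is discrete, only finitely many rounded jumps can join two given rounded labels.

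We round a state in the same way, and also record the colors of its four faces. The labels of a state in $\Om$ lie in a fixed compact set, so $\Om$ has only finitely many rounded states. At a vertex $v$ of a side, read the loop of the side from $v$ and round every term. We call the result the \emph{tag} of the side at $v$. Its $0$-th term is the rounded state at $v$, and it is shifted by one place when $v$ advances along the side. Because loops are $N$-periodic, there are only finitely many possible tags.

The \emph{type} of a piece is its isomorphism class as a cell complex mapping to $S_0$, together with its color, seams, rounded labels, rounded jumps and tags. There are countably many types of compact pieces. Orient each $b$-edge of $S_0$. To a type $T$ we associate an integer vector $\partial T$ with the following finitely many coordinates.

\smallskip\noindent(i) For each $b$-edge of $S_0$ and each ordered pair of tags, count the seams of $T$ over this edge with these tags at their initial and terminal vertices. A seam counts $+1$ if $T$ is on its left and $-1$ if $T$ is on its right.

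\smallskip\noindent(ii) For each tag, count the edges in sides of $T$ with this tag at their initial vertex. An edge counts $+1$ if $T$ is black and $-1$ if $T$ is white.

\smallskip
Write $|T|$ for the number of faces of $T$, and put
$$a(T)=\frac1{|T|}\sum_t{\rm Prob}\,(\mbox{the piece containing $t$ has type $T$}),$$
where $t$ runs over the representative faces. We discard the types with $a(T)=0$.

\begin{lem}\label{balance}
The series $\sum_Ta(T)\,\partial T$ converges absolutely, and its sum is $0$.
\end{lem}

\begin{proof}
The norm of $\partial T$ is at most a constant times $|T|$, and $\sum a(T)|T|$ is the number of faces of $S_0$. This gives absolute convergence.

Let each edge counted in a given coordinate with a given sign spread a unit mass evenly over the faces of its piece. By Lemma \ref{comb}(4) and mass transport, each coordinate of the sum is the expected signed count over a set of representatives for the edges of the plane. In (i), the left and right contributions of each edge cancel by Lemma \ref{loops}(2). In (ii), the black and white contributions of each edge cancel by Lemma \ref{loops}(1).
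\end{proof}

By (\ref{haar}), some type $T_0$ has a face over the image of $t_0$ with rounded label in $O$. The next step is a variant of an argument in \cite[Section 4]{Bo}.

\begin{lem}\label{finite}
There are integers $n(T)\geq0$, all but finitely many of them zero, such that $n(T_0)>0$ and $\sum n(T)\,\partial T=0$.
\end{lem}

\begin{proof}
Choose a finite set $\mathcal T_0$ of types, containing $T_0$, whose vectors span the span of all the $\partial T$. For a large finite set $\mathcal T\supset\mathcal T_0$, the tail $\sum_{T\notin\mathcal T}a(T)\,\partial T$ is as small as we like. So it equals $\sum_{T\in\mathcal T_0}\delta(T)\,\partial T$ with $|\delta(T)|<a(T)$. Put $\delta=0$ outside $\mathcal T_0$. By Lemma \ref{balance}, the numbers $a(T)+\delta(T)$, $T\in\mathcal T$, are a positive solution of a homogeneous linear system with integer coefficients. Such a system has a positive integer solution.
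\end{proof}

\section{The final assembly}\label{assembly}

\begin{proof}[Proof of Proposition \ref{core}]
Take $n(T)$ copies of each type $T$. Since the coordinates (i) sum to zero, we can glue all the seams in pairs, left to right, so that paired seams lie over the same edge of $S_0$ and have the same tags. Tags record colors, so we obtain a compact oriented black surface $\Sigma_1$ and a compact oriented white surface $\Sigma_2$. Their boundaries are made of sides. Every boundary vertex has a well defined tag, which is shifted by one place at each step along the boundary. Since the coordinates (ii) sum to zero, each tag occurs equally often in $\partial\Sigma_1$ and $\partial\Sigma_2$.

A piece with $r$ seams contributes at most $1-r/2$ to the Euler characteristic. So by Lemma \ref{comb}(4), every component of $\Sigma_1$ and $\Sigma_2$ has negative Euler characteristic. Let $N_*$ be a large common multiple of the numbers of edges in the boundary circles. Cap off each circle with $l$ edges by a disk with a cone point of order $N_*/l$. The resulting orbifolds are hyperbolic, so they are finitely covered by surfaces. Remove the preimages of the disks, and take disjoint copies to make all the degrees equal. This gives covers $\breve\Sigma_1$ and $\breve\Sigma_2$, of one common degree, in which every boundary circle has exactly $N_*$ edges.

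Each tag still occurs equally often in $\partial\breve\Sigma_1$ and $\partial\breve\Sigma_2$. A circle that carries a tag of least period $p$ carries it exactly $N_*/p$ times, and its other tags are the shifts of this one. So the circles of $\partial\breve\Sigma_1$ can be matched with those of $\partial\breve\Sigma_2$ and glued to them, preserving tags and the direction of the borders. Let $\Sigma$ be the resulting closed surface. It maps to $S_0$, and its faces have labels.

A vertex of $\Sigma$ either lies in the interior of a piece or has a tag. In the first case, it has the neighborhood of a vertex of a rounded decorated plane. In the second case, consider the $0$-th term of the tag. Its black faces are supplied by $\breve\Sigma_1$ and its white faces by $\breve\Sigma_2$, each once, and the labels and jumps of all the pieces at this vertex agree with it. In both cases there are exactly four faces at the vertex, and the relations of a decoration hold there. Hence $\Sigma$ is a finite cover of $S_0$ with a $V$-small decoration. Since $n(T_0)>0$, a face over the image of $t_0$ has its label in $O$. Lemma \ref{decor} completes the proof.
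\end{proof}

This proves Theorem \ref{general}. We now deduce the other statements of the introduction.

Suppose that $G$ has rank one and $\phi$ is quasi-Fuchsian, and let $f,\rho,g$ be as in Definition \ref{approx}. For small $U$, the local-to-global principle used in Lemma \ref{cusp} shows that $\lambda\mapsto f(\lambda)o$, where $o\in X$, is a quasi-isometric embedding with uniform constants. So $\rho$ is quasi-Fuchsian. As $U$ shrinks, $f$ tends pointwise to $g\phi$, so the limit set of $\rho$ tends to the image under $g$ of the limit set of $\phi$.

Let $H\subset X$ be a $\phi(\La)$-invariant smooth submanifold, possibly with boundary, with compact quotient. Choose a smooth compactly supported function $\chi\geq0$ on $H$ whose translates sum to $1$. For $p\in H$, let $\Phi(p)$ be the center of mass of the points $f(\lambda)\phi(\lambda)^{-1}p$ with weights $\chi(\phi(\lambda)^{-1}p)$. The map $\Phi:H\to X$ is smooth and intertwines $\phi|\La'$ with $\rho$. On a fixed compact subset of $H$, the map $f(\lambda)^{-1}\Phi\,\phi(\lambda)$ is a center of mass of boundedly many isometries close to $1$. So
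\begin{equation}\label{C2}
f(\lambda)^{-1}\Phi\,\phi(\lambda)\ \mbox{ tends to the inclusion of $H$ in $C^2_{\rm loc}$ as $U$ shrinks, uniformly in $\lambda$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
After passing to a finite cover, we may assume $\G\subset G$. A totally geodesic plane $H$ of curvature $-1$ is an orbit of a conjugate of the standard subgroup $SO^+(2,1)\cong PSL_2(\R)$ of $G$. Let $\phi$ be the inclusion of a cocompact surface group in this subgroup, and apply Theorem \ref{general}(b) with $g=1$. By (\ref{C2}), for small $U$ the map $\Phi$ is an immersion whose second fundamental form has norm less than $\epsilon$. It descends to the required surface.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Apply Theorem \ref{general}(b) to the inclusion of $Q$. By smoothing a neighborhood of the convex core, choose a $Q$-invariant convex domain $H$, with compact quotient, whose boundary is smooth and has positive definite shape operator $\mathcal S$. By (\ref{C2}), for small $U$ the map $\Phi$ is a nearly isometric immersion, and the shape operator $\mathcal S'$ of $\Phi|\partial H$ is close to $\mathcal S$. The pulled back metric on $H$ is thus complete, with convex boundary. Any two points of $H$ are joined by a geodesic of this metric, which $\Phi$ maps to a geodesic of $\HH^3$. So $\Phi$ is an embedding with closed convex image.

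Extend $\Phi$ to an equivariant homeomorphism of $\HH^3$ by sending outward normal rays isometrically to outward normal rays. At distance $r$ from $H$, its derivative in the directions orthogonal to the ray is
$$(\cosh r+\mathcal S'\sinh r)\;d\Phi\;(\cosh r+\mathcal S\sinh r)^{-1}.$$
Since $\mathcal S$ is uniformly positive definite, this is close to an isometry uniformly in $r$. So the bilipschitz constant of the extension tends to $1$ as $U$ shrinks, and for small $U$ its boundary map is a $K$-quasiconformal conjugacy.

A $K$-quasiconformal map of the sphere changes Hausdorff dimension by a factor of at most $K$. The dimensions of the limit sets of quasi-Fuchsian surface groups are dense in $[1,2]$ (see \cite{Ra}), so the last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anosov}]
Let $(e_i,h_i,f_i)$ be $\mathfrak{sl}_2$-triples for the simple restricted roots of $\fg$, and let $h=\sum c_ih_i$ be the element on which every simple root takes the value $2$. Then $(\sum e_i,h,\sum c_if_i)$ is an $\mathfrak{sl}_2$-triple with only even weights on $\fg$. It therefore defines a homomorphism $PSL_2(\R)\to G$. The resulting Fuchsian representations $\phi$ are Anosov for a minimal parabolic subgroup, and are Hitchin when $G=PSL_n(\R)$. Apply Theorem \ref{general}(a) to such a $\phi$, with $g=1$.

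We use three results of Kapovich, Leeb and Porti \cite{KLP}. A representation is Anosov if and only if its orbit map sends geodesics to uniform Morse quasigeodesics. A path that is Morse with given constants on all segments of a sufficiently large fixed length is Morse with controlled constants. Finally, for fixed constants, the end of a Morse ray in the flag manifold depends continuously on the ray. On balls of fixed radius, $f$ is as close as we like to a left translate of $\phi$. So for small $U$ the representation $\rho$ is Anosov, and in particular faithful. As $U$ shrinks, its boundary map tends pointwise to that of $\phi$.

Let $G=PSL_n(\R)$. For small $U$, the boundary map of $\rho$ sends one cyclically ordered quadruple to a positive quadruple of flags. This map is continuous and sends distinct points to transverse flags. Positive quadruples form a union of components of the set of pairwise transverse quadruples \cite{Lu,FG}. So every cyclically ordered quadruple has positive image. Thus the boundary map is positive, and $\rho$ is Hitchin \cite{FG}.
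\end{proof}

\begin{note}
The result of \cite{KM2} was used only in case (b) of Theorem \ref{general}. Case (a) with $G=PSL_2(\R)$, together with (\ref{C2}) for $H=\HH^2$, gives another proof of it.
\end{note}

\begin{note}\label{sharp}
Two examples show the limits of Theorem \ref{general}.

(1) Some hypothesis on $\phi$ is needed, even for uniform lattices. Let $G=PU(2,1)$, and let $\phi$ act freely, properly and cocompactly on a complex line. Let $\G$ be an arithmetic lattice derived from a division algebra of degree three, and suppose that $\phi$ is approximable in $\G$. For small $U$, the flat bundles of $\rho$ and $\phi|\La'$ have uniformly close transition functions, so they are isomorphic as topological bundles. Hence $\rho$ has extremal Toledo invariant, and it preserves a complex line \cite{To}. But two noncommuting elements of the division algebra generate it over its center, so they have no common eigenvector in $\C^3$. This is a contradiction.

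(2) The theorem fails for nonuniform lattices of higher rank. Let $\G=PSL_2(\Z[\sqrt2])$ in $G=PSL_2(\R)\times PSL_2(\R)$, and let $\phi$ be a hyperbolic holonomy in the first factor and trivial in the second. Let $f=(f_1,f_2)$ be a $U$-perturbation with $U$ small. Then $\lambda\mapsto f_1(\lambda)i$ is a quasi-isometry onto the upper half plane. So there are $\lambda_j$ of word length $O(j)$ with ${\rm Im}\,f_1(\lambda_j)i\geq e^j$. For $U$ small enough we have ${\rm Im}\,f_2(\lambda_j)i\geq e^{-j/2}$ for large $j$. The product of the two imaginary parts tends to infinity, so $\G f(\lambda_j)$ leaves every compact subset of $\G\backslash G$. But a perturbation that is virtually in $\G$ has finite image in $\G\backslash G$.
\end{note}

\end{document}
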